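\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{mainthm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rs}{rs}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Oh}{\mathscr{O}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
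\newcommand{\FF}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Xb}{\overline{X}{}'}

\begin{document}

\title{Gieseker's conjecture beyond the simply connected case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H30, 14G17, 13N10}

\begin{abstract}
Let $X$ be a smooth variety over an algebraically closed field $k$ of positive characteristic. We prove that if the tame fundamental group of $X$ has finitely many irreducible representations of dimension at most $r$, then every regular singular stratified bundle of rank at most $r$ has finite monodromy. The converse holds when $k$ is uncountable. We also prove a relative version of Gieseker's conjecture for arbitrary morphisms, under a condition satisfied by rational exponents and by almost all $p$-adic exponents. Resolution of singularities is not assumed.
\end{abstract}
\maketitle

By a theorem of Mal\v{c}ev and Grothendieck \cite{Gro}, the finite \'etale covers of a smooth complex variety control its regular singular connections. Over an algebraically closed field $k$ of characteristic $p>0$, the role of connections is played by stratified bundles, that is $\Oh_X$-coherent $\D_{X/k}$-modules. Gieseker conjectured in \cite{Gie} that these are all trivial on a simply connected smooth projective variety, and this was proved by Esnault and Mehta \cite{EM}. For open varieties one compares the tame fundamental group $\pi^t$ with the Tannaka group $\pi^{\rs}$ of regular singular stratified bundles, and Esnault \cite{Esn} raised the following question.

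\begin{conj}
If $X$ is smooth and connected and $\pi^t(X)$ is trivial, then $\pi^{\rs}(X)$ is trivial.
\end{conj}

Kindler \cite{Ki1} settled the case of abelian monodromy, and the main theorem of Battiston \cite{Bat} is the case of quasi-homogeneous spaces. Over $\overline{\FF}_p$, Esnault and Srinivas \cite{ES1} treated varieties having a normal projective compactification with boundary of codimension at least two. Our first result answers a broader question: on which varieties do all regular singular bundles come from tame covers?

\begin{mainthm}[see Thms.~\ref{thm:finite} and \ref{thm:converse}]\label{thm:1}
Let $X$ be a smooth connected variety over $k$ and let $r\geq1$. Consider the conditions:
\begin{itemize}
\item[a)] $\pi^t(X)$ has only finitely many isomorphism classes of irreducible representations over $k$ of dimension at most $r$;
\item[b)] every regular singular stratified bundle on $X$ of rank at most $r$ has finite monodromy, and so comes from a representation of $\pi^t(X)$.
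\end{itemize}
Then a) implies b). If $k$ is uncountable, a) and b) are equivalent.
\end{mainthm}

Thus, over an uncountable field, $\pi^{\rs}(X)=\pi^t(X)$ exactly when $\pi^t(X)$ has finitely many irreducible representations in each dimension. The conjecture is the case of the trivial group. The theorem also applies to infinite groups, for instance those of Siegel modular varieties (Example~\ref{ex:siegel}). Over $\overline{\FF}_p$, b) does not imply a) (Remark~\ref{rem:ss}).

\medskip

Our second result is relative, and puts no restriction on the fundamental groups. It needs a condition on the exponents, which are $p$-adic integers. For $\beta\in\Z_p$ let
\[\|\beta\|_n=p^{-n}\min\{|b| : b\in\Z,\ b\equiv\beta \bmod p^n\}.\]
Let $\Lambda(E)\subset\Z_p$ be the group generated by $1$ and by the exponents of $E$ along all boundary divisors. We say that $E$ has \emph{well spread exponents} if for every finite $B\subset\Lambda(E)\setminus\Z$ there is $\epsilon>0$ such that the set
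\[\{n : \|\beta\|_n\geq\epsilon\text{ for all }\beta\in B\}\]
has positive upper density. For a rational $\beta\notin\Z$ one has $\liminf\|\beta\|_n>0$. If the digits of $\beta$ form a normal sequence, then $\|\beta\|_n<\epsilon$ on a set of density $2\epsilon$. So the condition holds on proper varieties, for rational exponents, and for the group generated by Haar-almost any finite family of $p$-adic integers. We write $\pi(E)$ for the monodromy group of $E$.

\begin{mainthm}[see Section~\ref{sec:rel}]\label{thm:2}
Let $f:(Y,y)\to(X,x)$ and $f_0:(Y_0,y_0)\to(X,x)$ be morphisms of pointed smooth connected varieties. Let $E$ be a regular singular stratified bundle of rank $r$ on $X$ such that $f^*E$ has well spread exponents.
\begin{itemize}
\item[i)] If the image of $\pi^t(Y)$ in $\pi^t(X)$ is contained in that of $\pi^t(Y_0)$, then $\pi(f^*E)\subset\pi(f_0^*E)$ in $\GL(E_x)$.
\item[ii)] If $f^*E$ is irreducible, then $\pi^t(X)$ has an $r$-dimensional representation whose restriction to $\pi^t(Y)$ is irreducible.
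\end{itemize}
\end{mainthm}

For such exponents, a morphism which is trivial on $\pi^t$ therefore kills the monodromy, and one which is surjective on $\pi^t$ preserves it (Corollary~\ref{cor:rel}). For projective varieties the first statement is due to Esnault and Srinivas \cite{ES2}, see also \cite{Sun}. Towards the second, again for projective varieties, Sun and Zhang \cite{SZ} proved that pullback is fully faithful, and Langer \cite{La2} treated surjective morphisms. Part ii) yields an open version of a theorem of Esnault and Sun \cite{ESun}. We do not know whether the condition on the exponents can be dropped from Theorem~\ref{thm:2}. Theorem~\ref{thm:1} does not need it.

\medskip

The general strategy is that of \cite{EM}: the Frobenius descents of $E$ form a bounded family, and Hrushovski's theorem produces periodic bundles in it. As in \cite{Sun}, we use frames at a base point. On an open variety, the step from one descent to the next also involves a modification along the boundary, prescribed by one digit of the exponents. We therefore study compositions of finitely many maps, and we need periodic points for compositions containing a prescribed pattern of digits. We find them when the pattern has positive density, which leads to Theorem~\ref{thm:2}. Exponents such as $\sum p^{n^2}$ escape this argument. Under the hypothesis of Theorem~\ref{thm:1}, the long runs of zero digits act through the Frobenius of a variety over a finite field, and we show that their lengths can be changed so as to become periodic.

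Section~\ref{sec:rs} contains the local theory and Section~\ref{sec:dyn} the results on periodic points. In Section~\ref{sec:states} we build the bounded family on a Galois alteration, and in Section~\ref{sec:descent} we descend from the alteration to $X$. The two theorems are proved in Sections~\ref{sec:finite} and~\ref{sec:rel}.

\subsection*{Notation and conventions}
The field $k$ is algebraically closed of characteristic $p$. We put $q=p^2$ and denote by $F$ the absolute $q$-th power Frobenius. Varieties are separated and of finite type, and constructible sets are identified with their $k$-points. Representations of profinite groups are continuous, on finite dimensional discrete $k$-vector spaces.

A \emph{partial good compactification} of $X$ is an open embedding in a smooth variety whose complement is a strict normal crossings divisor. A \emph{divisorial valuation} is the valuation of a prime divisor on a normal model. Its \emph{wild inertia group} consists of the automorphisms $g$ with $v(gc/c-1)>0$ for all $c\neq0$. An \'etale cover is tame if its Galois closure has trivial wild inertia at all divisorial valuations \cite{KS}.

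\section{Regular singular stratified bundles and their exponents}\label{sec:rs}

Let $E$ be a stratified bundle on a smooth connected variety $X$. Let $E_n\subset E$ be the subsheaf annihilated by the differential operators of order $<q^n$ that annihilate $1$. It is a vector bundle for the action $c\cdot e=c^{q^n}e$, and $F^*E_{n+1}=E_n$. By Katz's theorem \cite[Thm.~1.3]{Gie}, stratified bundles are equivalent to such sequences. The \emph{shift} $E^{(n)}$ is the stratified bundle $(E_{n+m})_{m\geq0}$.

A \emph{logarithmic extension} of $E$ to a partial good compactification $\overline X$, with boundary $D=\bigcup D_j$, is a torsion free coherent extension stable under $\D_{\overline X/k}(\log D)$. One calls $E$ \emph{regular singular} if it has one for every $\overline X$. We will use the following known facts.

\begin{proposition}\label{prop:known}\leavevmode
\begin{itemize}
\item[i)] \emph{(\cite{Ki2}, \cite[Thm.~1.3]{Ki3})} Regular singularity can be checked at the generic points of the boundary. It is preserved by pullbacks, tensor operations and subquotients. Regular singular bundles with finite monodromy are equivalent to representations of $\pi^t(X)$. We write $E_\rho$ for the bundle attached to $\rho$.
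\item[ii)] \emph{(\cite{dS,Ki1,Ki2}, \cite[\S5]{Bat})} Stratified bundles extend across closed subsets of codimension at least two and descend along finite universal homeomorphisms. The group $\pi(E)$ is smooth and is unchanged by restriction to a dense open subset. If $g$ is an alteration, $\pi(g^*E)$ contains the identity component of $\pi(E)$.
\item[iii)] \emph{(\cite[\S3]{Gie}, \cite[Thm.~5.2]{Ki2})} For a locally free logarithmic extension $\bar E$ one has $\bar E|_{D_j}=\bigoplus_{\alpha\in\Z_p}\bar E_{j,\alpha}$, where $t_j^m\partial_{t_j}^{(m)}$ acts on $\bar E_{j,\alpha}$ by $\binom{\alpha}{m}$ and $t_j$ is an equation of $D_j$. The $\alpha$ which occur are the \emph{exponents}. Modulo $\Z$ they depend only on $E$. For each section $\tau$ of $\Z_p\to\Z_p/\Z$, a regular singular $E$ has a unique locally free logarithmic extension with exponents in the image of $\tau$, its \emph{$\tau$-extension}.
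\item[iv)] \emph{(\cite{EK}, \cite[XIII]{SGA1}, applied to an alteration)} The group $\pi^t(X)$ is topologically finitely generated.
\end{itemize}
\end{proposition}

Each $\alpha\in\Z_p$ has a unique expansion $\sum a_nq^n$ with \emph{digits} $a_n\in\{-1,0,\dots,q-2\}$. With these digits, $\alpha$ is an integer if and only if almost all $a_n$ vanish, and it is rational if and only if they are eventually periodic. We put
\[\alpha_{<n}=\sum_{m<n}a_mq^m,\qquad \alpha^{(n)}=(\alpha-\alpha_{<n})/q^n.\]
Note that $|\alpha_{<n}-\beta_{<n}|<q^n$ for all $\alpha,\beta$. Near a point of $\overline X$, let $t_1,\dots,t_s$ be equations of the branches of $D$. For $m_i=(m_{ij})_j\in\Z^s$ we write $t^{m_i}=\prod_jt_j^{m_{ij}}$.

\begin{lemma}\label{lem:bases}
Let $\bar E$ be a locally free extension of $E$ to $\overline X$.
\begin{itemize}
\item[i)] If $\bar E$ is logarithmic, then for each $n$ it has, near each point, a basis $(b_i)$ with $b_i|_{D_j}\in\bar E_{j,\alpha_{ij}}$ and $t^{-\alpha_{i,<n}}b_i\in E_n$.
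\item[ii)] Suppose that for each $n$ there are local bases $(b_i)$ of $\bar E$ and $m_i\in\Z^s$ with $t^{-m_i}b_i\in E_n$. Then $\bar E$ is logarithmic, and $b_i|_{D_j}$ lies in the sum of the $\bar E_{j,\alpha}$ with $\alpha\equiv m_{ij}\bmod q^n$.
\end{itemize}
\end{lemma}
\begin{proof}
i) A basis which works for $n$ works for smaller values, so we may assume that distinct exponents are distinct modulo $q^n$. Complete the $t_j$ to \'etale coordinates $t_1,\dots,t_d$ by adding units. The operators $t_j^m\partial_{t_j}^{(m)}$ with $m<q^n$ generate a copy of the algebra of functions $(\Z/q^n)^d\to k$. They thus define a grading of $\bar E$ by $(\Z/q^n)^d$. Multiplication by $t_j$ adds the $j$-th unit vector to the degree, and the part of degree zero over $X$ is $E_n$. Choose a basis of homogeneous sections, and multiply them by monomials in $t_{s+1},\dots,t_d$ so that the last $d-s$ components of their degrees vanish. This basis works, because a section of degree $(m_j)$ restricts on $D_j$ to the summand with $\alpha\equiv m_j$.

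ii) A logarithmic operator of order $<q^n$ acts on $cb_i$ as it does on $ct^{m_i}$, and it preserves $t^{m_i}\Oh_{\overline X}$.
\end{proof}

Pulling back these bases, we see that the exponents of a pullback of $\bar E$ along a divisor with valuation $v$ are the numbers
\begin{equation}\label{eq:pull}
\textstyle\sum_j v(t_j)\alpha_{ij}.
\end{equation}
In particular $\Lambda(g^*E)\subset\Lambda(E)$ for an alteration $g$, and a bundle with finite monodromy has rational exponents. Tensor operations and subquotients do not enlarge $\Lambda(E)$ either.

\begin{lemma}\label{lem:shift}
Let $\bar E$ be a $\tau$-extension. The sections $t^{-\alpha_{i,<n}}b_i$ of Lemma~\ref{lem:bases} span an extension $\bar E_n$ of $E_n$ which is independent of choices. It is a logarithmic extension of $E^{(n)}$, with exponents $\alpha^{(n)}$. Locally, $\bar E_{n+1}$ has a basis $(e_i)$ such that $(t^{a_i}F^*e_i)$ is a basis of $\bar E_n$, where $a_{ij}$ is the $n$-th digit of $\alpha_{ij}$. On $D_j$ these sections lie in the summands of exponents $\alpha_{ij}^{(n+1)}$ and $\alpha_{ij}^{(n)}$ respectively.
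\end{lemma}
\begin{proof}
The matrix relating two such families in $E$ consists of $q^n$-th powers with poles of order $<q^n$ along each $D_j$. Hence it is regular. Now take $(b_i)$ as in Lemma~\ref{lem:bases} for $n+m$, with $m$ arbitrarily large. Part ii) of that lemma, applied to $\bar E_n$ and $\bar E_{n+1}$, gives the other assertions with $e_i=t^{-\alpha_{i,<n+1}}b_i$.
\end{proof}

\section{A little algebraic dynamics}\label{sec:dyn}

Let $Q$ be a scheme of finite type over $k$. A \emph{partial map} is a map $\theta$ from a constructible subset of $Q$ to $Q$, whose domain is a finite union of smooth locally closed subvarieties on each of which $\theta$ is a morphism. We call it \emph{inseparable} if these morphisms have zero differential. A composition of partial maps is inseparable as soon as one factor is.

If the domain is not empty, the \emph{size} $\sigma(\theta)$ is the pair formed by the dimension of the closure of the image and its number of irreducible components of that dimension. Sizes are well ordered lexicographically, and $\sigma(\theta\eta)\leq\sigma(\theta)$.

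We use Hrushovski's theorem in the following form (\cite{Hru}, \cite[Thm.~0.1]{Var}). Let $Z$ be a geometrically irreducible variety over a finite field, $Z'\subset Z$ a dense open subset and $\vartheta:Z'\to Z$ a dominant morphism. Then some geometric point $z$ of $Z'$ is mapped by $\vartheta$ to a Galois conjugate of $z$. As observed in \cite{Fak}, the orbit of such a point stays in $Z'$ and is periodic.

\begin{lemma}\label{lem:periodic}
Let $\theta,\eta$ be partial maps with $\theta$ inseparable. If $\theta\eta\theta$ has non-empty domain and $\sigma(\theta\eta\theta)=\sigma(\theta)$, then $\theta\eta$ has a periodic point.
\end{lemma}
\begin{proof}
Let $I$ be the closure of the image of $\theta$. By hypothesis, each component of $I$ of maximal dimension lies in the closure of $\theta\eta(I)$. So it is dominated, under $\theta\eta$, by a component of maximal dimension. Following these predecessors we reach a cycle. Hence a power of $\theta\eta$ restricts to a dominant morphism $\vartheta:Z'\to Z$ with zero differential, where $Z$ is smooth and irreducible and $Z'\subset Z$ is open.

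Spread this out over $S=\Spec A$, with $A\subset k$ finitely generated, so that the same properties hold on all geometric fibres. By Hrushovski's theorem, a closed fibre contains a fixed point of some $\vartheta^N$. The fixed point scheme of $\vartheta^N$ is \'etale over $S$ by the Jacobian criterion, since $d\vartheta^N=0$. Being non-empty, it meets the generic fibre, so it has a $k$-point.
\end{proof}

A \emph{factor} of a word is a block of consecutive letters. Given partial maps $\theta_a$ indexed by letters, we put $\theta_v=\theta_{a_1}\cdots\theta_{a_m}$ for $v=a_1\cdots a_m$. The next lemma is a form of Poincar\'e recurrence; the nested pattern is that of Zimin words.

\begin{lemma}\label{lem:words}
In an infinite word on a finite alphabet, let $v_0$ be a factor which occurs with positive upper density. Then there are factors $v_1,v_2,\dots$ of the form $v_{i+1}=v_iw_iv_i$.
\end{lemma}
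\begin{proof}
Suppose that $v_i$ occurs with positive upper density. Restricting the positions to a residue class, we get a set of non-overlapping occurrences of upper density $\delta>0$. Those at distance more than $2/\delta$ from the next one have upper density at most $\delta/2$. For the others there are finitely many possible intermediate words $w_i$. So some $v_iw_iv_i$ occurs with positive upper density.
\end{proof}

\begin{proposition}\label{prop:closing}
Let $\theta_a$ be finitely many inseparable partial maps. Consider an infinite word such that $\theta_v$ has non-empty domain for each of its factors $v$. If $v_0$ occurs with positive upper density, then $\theta_w$ has a fixed point for some word $w$ containing $v_0$.
\end{proposition}
\begin{proof}
With $v_i$ as in Lemma~\ref{lem:words}, the sizes $\sigma(\theta_{v_i})$ do not increase. Two consecutive ones are equal, and Lemma~\ref{lem:periodic} applies.
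\end{proof}

The following variant has no density hypothesis. For a scheme $R$ of finite type over $\FF_q$, let $\Fr$ be the Frobenius $k$-endomorphism of $R_k$. It is bijective on $R(k)$.

\begin{proposition}\label{prop:gaps}
Let $\Psi_u:\Omega_u\to R_k$ be finitely many $k$-morphisms defined on open subsets of $R_k$. Suppose that there are infinite sequences of points $y_i$, indices $u_i$ and integers $m_i\in\Z$ with $y_i=\Psi_{u_i}\Fr^{m_i}(y_{i+1})$. Then some non-empty product of maps $\Psi_u\Fr^m$, with $m\geq1$, has a fixed point.
\end{proposition}
\begin{proof}
The $\Psi_u$ are defined over a finitely generated ring $A\subset k$. We may assume that $S=\Spec A$ is geometrically irreducible over some $\FF_{q^e}$. Replacing the $\Psi_u$ by the $\Psi_u\Fr^m$ with $0\leq m<e$, and $\Fr$ by $\Fr^e$, we may take $e=1$. Each $s\in S(k)$ gives morphisms $\Psi_{u,s}$. We have $\Psi_u=\Psi_{u,c}$ for the tautological point $c\in S(k)$, and $\Fr\Psi_{u,s}=\Psi_{u,\Fr s}\Fr$.

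For a word $v=u_1\cdots u_K$ and $\mathbf s\in S^K(k)$ put $\Psi_{v,\mathbf s}=\Psi_{u_1,s_1}\cdots\Psi_{u_K,s_K}$. Then
\begin{equation}\label{eq:twist}
\Psi_{u_1}\Fr^{m_1}\cdots\Psi_{u_K}\Fr^{m_K}=\Psi_{v,\mathbf s}\Fr^{m_1+\dots+m_K},\qquad s_i=\Fr^{m_1+\dots+m_{i-1}}c.
\end{equation}
The domains of the $\Psi_{v,\mathbf s}$ form an open subset of $S^K\times R$. It is non-empty if $v$ is a factor of the given infinite word. For such $v$, by generic constructibility, there is a dense open $O_v\subset S^K$ on which $\Psi_{v,\mathbf s}$ has non-empty domain and constant size $\sigma(v)$.

We claim that $(c,\Fr^Jc,\dots,\Fr^{(K-1)J}c)\in O_v$ for all large $J$. Choose a Noether normalization $S\to\mathbb A^d$. The image $z$ of $c$ has algebraically independent coordinates. The image of $S^K\setminus O_v$ lies in the zero set of a non-zero polynomial $P$ over $\FF_q$. If $q^J>\deg P$, distinct monomials of $P$ give distinct monomials of $P(z,z^{q^J},\dots,z^{q^{(K-1)J}})$. This proves the claim.

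By \eqref{eq:twist}, the maps $\theta_u=\Psi_u\Fr^J$ therefore satisfy $\sigma(\theta_v)=\sigma(v)$ once $J$ is large in terms of $v$. In particular $\sigma(vwv)\leq\sigma(v)$, and Lemma~\ref{lem:words} gives factors with $\sigma(vwv)=\sigma(v)$. Choose $J$ large for both $v$ and $vwv$, and apply Lemma~\ref{lem:periodic}.
\end{proof}

\section{The bounded family attached to a stratified bundle}\label{sec:states}

Fix $x\in X(k)$. By de Jong's theorem \cite[Thm.~7.3]{dJ} there are an alteration $\nu:X'\to X$, a smooth projective compactification $\Xb$ of $X'$, and a finite group $G$ of automorphisms of $(\Xb,X')$ with the following properties. The map $\nu$ is $G$-invariant and $k(X')^G/k(X)$ is purely inseparable. The boundary $D=\bigcup D_j$ has strict normal crossings, and $gD_j=D_j$ whenever $gD_j$ meets $D_j$. Moreover $X'$ can be chosen to dominate a given finite \'etale Galois cover of $X$.

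Let $X'_x$ be the reduced fibre over $x$. By Zariski's main theorem, $G$ is transitive on its connected components.

\subsection{States and paths}
Let $\mathcal L$ be a finite set of \emph{labels}. A \emph{graded bundle} is a vector bundle $\E$ on $\Xb$ with decompositions $\E|_{D_j}=\bigoplus_{\lambda\in\mathcal L}\E_{j,\lambda}$ whose projectors commute on the intersections $D_j\cap D_{j'}$. We require each label to occur in some non-zero summand. The \emph{type} of $\E$ consists of its rank $r$, the set $\mathcal L$ and the ranks of the summands. Up to renaming the labels, there are finitely many types of rank $r$.

A local basis $(e_i)$ is \emph{adapted} if each $e_i|_{D_j}$ lies in one summand $\E_{j,\lambda_{ij}}$. Let $t^{[il]}$ be the product of the $t_j$ with $\lambda_{ij}\neq\lambda_{lj}$, and let $\A$ be the ring of matrices whose $(i,l)$ entry is divisible by $t^{[il]}$. Two adapted bases with the same labels differ by an element of $\A^\times$.

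Adapted bases exist near every point, also in families. Indeed, lift a basis of common eigenvectors in the fibre, and suppose that it is already adapted along $D_1,\dots,D_{m-1}$. By commutation, the $(i,l)$ entry of a projector on $D_m$ is divisible by each $t_j$ with $j<m$ and $\lambda_{ij}\ne\lambda_{lj}$. Lift the projectors to matrices with the same divisibility, and apply to $e_i$ the one of label $\lambda_{im}$. The new basis is adapted along $D_1,\dots,D_m$.

Let $v$ be a divisorial valuation of $k(X')$, with centre $\xi\in\Xb$. Let $I_v\subset G$ be its inertia group if $\xi\in X'$, and its wild inertia group if $\xi\in D$. An element $g\in I_v$ fixes $\xi$, acts trivially on its residue field, and satisfies $gt_j/t_j\in1+\m_\xi$ for each branch through $\xi$.

\begin{definition}
A \emph{state} is a graded bundle $\E$ with a $G$-linearization respecting the labels and with a $G$-invariant basis of $\E|_{X'_x}$, called the \emph{frame}, subject to the following condition:
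\begin{itemize}
\item[$(*)$] for each divisorial valuation $v$, with centre $\xi$, and each $g\in I_v$, the matrix $M$ of $g$ in an adapted basis at $\xi$ lies in $1+\m_\xi\A$.
\end{itemize}
\end{definition}

Condition $(*)$ does not depend on the basis, since $g(U)\equiv U$ modulo $\m_\xi\A$ for $U\in\A$. It is closed in families: we always have $M\in\A$, and $(*)$ asks that the functions $(M_{il}-\delta_{il})/t^{[il]}$ vanish along the closure of $\xi$.

A \emph{digit vector} is a function $a:\mathcal L\to\{-1,\dots,q-2\}$. Put $a_i=(a(\lambda_{ij}))_j$. We define $\Phi_a\E$ as the extension of $F^*\E|_{X'}$ with adapted bases
\[t^{a_i}F^*e_i,\]
keeping the labels. A change of basis $U\in\A^\times$ becomes $(t^{a_i-a_l}U_{il}^q)$. This is again in $\A^\times$ because digits differ by at most $q-1$, so $\Phi_a\E$ is a well defined graded bundle. It inherits a linearization and a frame. The matrix of $g$ becomes $(g(t^{a_i})t^{-a_l}M_{il}^q)$, so $(*)$ is preserved and $\Phi_a\E$ is a state of the same type.

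A \emph{path} is a sequence of states $\E_n$ and digit vectors $a_n$, with isomorphisms $\Phi_{a_n}\E_{n+1}\simeq\E_n$. For an infinite path $(\E_n)_{n\geq0}$ put $\alpha(\lambda)=\sum a_n(\lambda)q^n$ and $\alpha_{ij}=\alpha(\lambda_{ij})$. If $(e_i)$ is an adapted basis of $\E_n$, then
\begin{equation}\label{eq:basis}
b_i=t^{\alpha_{i,<n}}F^{n*}e_i
\end{equation}
is an adapted basis of $\E_0$.

\begin{proposition}\label{prop:path}
Let $E$ be a regular singular stratified bundle on $X$, with a basis of $E_x$. The extensions of Lemma~\ref{lem:shift}, for a $\tau$-extension of $E'=\nu^*E$, form an infinite path $(\E_n)$.
\end{proposition}
\begin{proof}
We take the exponents as labels. They are distinct modulo $\Z$, so their shifts $\alpha^{(n)}$ remain distinct. The linearizations come from the uniqueness of the $\tau$-extension, and the frames from the basis of $E_x$. Lemma~\ref{lem:shift} gives $\Phi_{a_n}\E_{n+1}=\E_n$. It remains to check $(*)$. Since shifts of $E$ are regular singular, it suffices to do so for $\E_0$.

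If $\xi\in X'$, then $M=1$ in a basis pulled back from $X$. If $\xi\in D$, the restriction of $v$ to $k(X)$ belongs to a boundary divisor of a partial good compactification of $X$. Fix a uniformizer $\varpi$ and a logarithmic lattice of $E$ there. For each $n$, Lemma~\ref{lem:bases} gives a basis $(\mu_l)$ of this lattice and an adapted basis $(b_i)$ of $\E_0$ at $\xi$ such that $\varpi^{-m_l}\mu_l$ and $t^{-\alpha_{i,<n}}b_i$ lie in $E'_n$, for some integers $m_l$. Hence
\[b_i=\sum_lB_{il}\mu_l,\qquad B_{il}=t^{\alpha_{i,<n}}c_{il}^{q^n}\varpi^{-m_l},\quad c_{il}\in k(X').\]
The two lattices are fixed, so the entries of $B^{\pm1}$ have valuation at least $-C$, with $C$ independent of $n$.

An element $g\in I_v$ fixes $\varpi$ and the $\mu_l$, and multiplies $c_{il}^{q^n}$ by an element of $1+\m_v^{q^n}$. So $M=g(B)B^{-1}$ differs from the diagonal matrix with entries $g(t^{\alpha_{i,<n}})/t^{\alpha_{i,<n}}\in1+\m_\xi$ by terms of valuation at least $q^n-2C$. For large $n$ this exceeds $v(t_1\cdots t_s)$. As $M\in\A$, condition $(*)$ follows.
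\end{proof}

\subsection{Boundedness}
Fix a very ample divisor on $\Xb$. We use Langer's theorem \cite[Thm.~4.4]{La1} in the following form: reflexive sheaves of given rank form a bounded family if their maximal slopes are bounded above and the three leading coefficients of their Hilbert polynomials lie in a finite set.

\begin{proposition}\label{prop:bounded}
For each $r$ there is a bounded family of bundles such that, for every infinite path of rank $r$, the bundle $\E_n$ belongs to it for all large $n$.
\end{proposition}
\begin{proof}
In this proof $O(1)$ depends only on $r$ and on the polarized pair $(\Xb,D)$. If $x_n=cx_{n+1}+O(1)$ with $c\geq2$, then $x_n=O(1)$ for large $n$. From
\begin{equation}\label{eq:incl}
(F^*\E)(-qD)\subset\Phi_a\E\subset(F^*\E)(qD)
\end{equation}
we get $q\mu_{\max}(\E_{n+1})\leq\mu_{\max}(\E_n)+O(1)$. We also get $c_1(\E_n)=qc_1(\E_{n+1})+O(1)$ in the lattice of numerical classes. So for large $n$ the maximal slope is bounded above and $c_1$ lies in a finite set. This suffices for curves.

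In higher dimension, restrict everything to a complete intersection surface $\Sigma$ transversal to the strata of $D$. The graded bundle $\Phi_a\E$ still makes sense when the digits $a(j,\lambda)$ depend on $j$. On the curve $\Sigma\cap D_j$, its summand of label $\lambda$ agrees with $(F^*\E_{j,\lambda})(-a(j,\lambda)D_j)$ up to bounded modifications at the crossing points. Therefore
\[\deg(\Phi_a\E)_{j,\lambda}=q\deg\E_{j,\lambda}+O(1).\]
So for large $n$ the summands of $\E_n$, and of all $\Phi_a\E_n$, have degree $O(1)$.

Raising one digit $a(j,\lambda)$ by one replaces $\Phi_a\E$ by the kernel of its projection to $(\Phi_a\E)_{j,\lambda}$. We pass from $F^*\E_{n+1}$ to $\E_n$ by a bounded number of such steps and their inverses. Hence $\chi(\Sigma,\E_n)=\chi(\Sigma,F^*\E_{n+1})+O(1)$ for large $n$. By Riemann--Roch, $\ch_2(\E_n)=q^2\ch_2(\E_{n+1})+O(1)$ on $\Sigma$. Thus $\chi(\Sigma,\E_n)=O(1)$ for large $n$, and Langer's theorem applies.
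\end{proof}

Fix a type. Choose $m$ and a finite set of polynomials such that the bundles of Proposition~\ref{prop:bounded} and $\Oh^r$ are $m$-regular with Hilbert polynomial in this set. Let $\U$ be the class of states of our type whose bundle has these two properties. Belonging to $\U$ is an open condition in families.

\begin{lemma}\label{lem:param}
There is a family of states over a scheme $Q$ of finite type whose members are exactly the states in $\U$. Each $\Phi_a$ is induced, up to isomorphism of states, by an inseparable partial map $\theta_a$ of $Q$. For a word $v$, the domain of $\theta_v$ is the open set of states which stay in $\U$ at each step of $\Phi_v$.
\end{lemma}
\begin{proof}
The bundles, with a basis of $H^0(\E(m))$, are parametrized by a subscheme of a finite union of Quot schemes. The projectors, the linearization and the frame are parametrized by a scheme of finite type over it. Let $Q$ be the reduced closed subscheme defined by $(*)$. Every family of states in $\U$ over a reduced base is Zariski locally pulled back from $Q$.

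We can apply $\Phi_a$ to a family over a reduced base $T$, using the Frobenius of $\Xb\times T$. This gives the openness. That Frobenius factors through the relative Frobenius $T\to T^{(q)}$, so the new family is pulled back from a family over $T^{(q)}$. Where the latter lies in $\U$, it is locally induced by morphisms to $Q$. Composing them with $T\to T^{(q)}$, for $T$ running through a smooth stratification of $Q$, we obtain $\theta_a$.
\end{proof}

\section{Descent along the alteration}\label{sec:descent}

The alteration $\nu$ may be wildly ramified. Condition $(*)$ is what allows us to return to regular singular bundles on $X$.

\begin{proposition}\label{prop:descent}
Let $(\E_n)$ be an infinite path and let $E'=(\E_n|_{X'})$.
\begin{itemize}
\item[i)] $\E_0$ is a logarithmic extension of $E'$ with exponents $\alpha(\lambda)$, $\lambda\in\mathcal L$.
\item[ii)] There is a regular singular stratified bundle $E$ on $X$ with $\nu^*E\simeq E'$ equivariantly. The frames come from a basis of $E_x$.
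\item[iii)] If the path is periodic, then $E=E_\rho$ for a representation $\rho$ of $\pi^t(X)$.
\end{itemize}
\end{proposition}
\begin{proof}
Part i) follows from \eqref{eq:basis} and Lemma~\ref{lem:bases}.

Over a dense open $U\subset X$, the map $\nu$ is a $G$-torsor followed by a finite universal homeomorphism. So $E'$ descends to a stratified bundle $E$ on $U$. Let $K'=k(X')$, let $v$ be a divisorial valuation of $K'$ with centre $\xi$, and put $\mathcal M=\E_0\otimes\Oh_v$. Choose $\gamma\in K'$ with $\sum_{g\in I_v}g\gamma=1$.

Fix $n$, and take $m\geq n$ with $q^m>-q^nv(\gamma)$. Let $(e_i)$ be an adapted basis of $\E_m$ at $\xi$, and put $f_i=F^{m*}e_i$. Then $b_i=t^{\alpha_{i,<m}}f_i$ is a basis of $\mathcal M$. For $g\in I_v$, condition $(*)$ for $\E_m$ gives
\[t^{\alpha_{i,<m}}(gf_i-f_i)=\sum_l(M_{il}-\delta_{il})^{q^m}t^{\alpha_{i,<m}-\alpha_{l,<m}}b_l\in\m_v^{q^m}\mathcal M.\]
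The elements $\mu_i=\sum_{g\in I_v}g(\gamma^{q^n}f_i)$ are $I_v$-invariant rational sections of $E'_n$. Since $\gamma^{q^n}$ has trace $1$, the estimate gives $t^{\alpha_{i,<m}}\mu_i\equiv b_i$ modulo $\m_v\mathcal M$. So $\mathcal M$ has a basis consisting of multiples of the $\mu_i$.

It follows that $\mathcal M^{I_v}$ has a basis $(\varpi^{m_i}\mu_i)$, where $\varpi$ is a uniformizer of $K'^{I_v}$ and $m_i\in\Z$. If $\xi\in X'$, then $m_i=0$. As $n$ was arbitrary, Lemma~\ref{lem:bases} shows that $\mathcal M^{I_v}$ is stable under logarithmic differential operators. If $\xi\in X'$, it is stable under all differential operators.

The extension $K'^{I_v}/K'^G$ is tame at $v$, and it is unramified if $\xi\in X'$. Logarithmic operators extend to logarithmic operators in a tame extension, and regular operators to regular ones in an unramified extension. Hence the lattice of $G$-invariant elements of $\mathcal M$ has the same stability over $K'^G$. Finally $(K'^G)^{q^e}\subset k(X)$ for some $e$, so $E$ is generically a pullback of a shift of the bundle over $K'^G$. Shifts and pullbacks preserve the existence of both kinds of lattices, by Lemmas~\ref{lem:bases} and~\ref{lem:shift}.

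A valuation above a prime divisor of $X$ has its centre in $X'$. Thus $E$ extends across the points of codimension one, hence to $X$, and it is regular singular. The isomorphism $\nu^*E\simeq E'$ extends from the dense open subset by Proposition~\ref{prop:known} ii). The $G$-invariant functions on $X'_x$ are constant, so the frames come from $E_x$. This proves ii).

If the path is periodic, $E'$ is trivialized by a finite \'etale cover, by the Lang torsor argument of \cite{LS}. Then $E$ has finite monodromy, and Proposition~\ref{prop:known} i) gives iii).
\end{proof}

\section{Finiteness of the monodromy}\label{sec:finite}

\subsection{From representations to stratified bundles}

\begin{theorem}\label{thm:finite}
If $\pi^t(X)$ has finitely many irreducible representations of dimension at most $r$, then every regular singular stratified bundle $E$ of rank at most $r$ has finite monodromy.
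\end{theorem}
\begin{proof}
We may assume that $E$ has rank $r$. The intersection $\Pi$ of the kernels of these irreducible representations is open, hence topologically finitely generated. In any $r$-dimensional representation of $\pi^t(X)$, the image of $\Pi$ is unipotent, so it is nilpotent of bounded class and exponent. Therefore all these representations factor through one finite quotient. We choose $X'$ dominating the corresponding cover, and work with states of the type given by $E$. We call a state \emph{trivial} if its underlying bundle is trivial.

\emph{Step 1: on a periodic path all digits vanish and all states are trivial.} By Proposition~\ref{prop:descent} and the choice of $X'$, the stratified bundle $(\E_n|_{X'})$ is trivial. Its exponents are thus integers, and their digits, being periodic, are all zero. So $(\E_n)$ is a stratified bundle on $\Xb$. It is trivial because it is so on $X'$.

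\emph{Step 2: there is $N$ such that every path of $N$ steps in $\U$ contains a trivial state.} Triviality is a constructible condition on $Q$. Restrict the $\theta_a$ to the non-trivial states. If there were no such $N$, K\"onig's lemma would give an infinite word all of whose factors have non-empty domain. Some letter in it has positive upper density. Proposition~\ref{prop:closing} would give a periodic path of non-trivial states, against Step~1.

\emph{Step 3: the trivial states.} Fix $x'\in X'_x$. The frame at $x'$ trivializes the bundle of a trivial state. In this basis the linearization is a homomorphism $G\to\GL_r$, and the projectors are constant matrices, since the $D_j$ are connected and projective. The projectors have prescribed ranks, commute when the divisors meet, and are permuted by $G$. Condition $(*)$ says that the groups $I_v$ act trivially. The existence of the frame says that the stabilizer of the connected component of $x'$ in $X'_x$ acts trivially.

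All these conditions are defined over $\FF_q$. So the isomorphism classes of trivial states are the $k$-points of a reduced $\FF_q$-scheme $R$ of finite type, on which $\Phi_0$ acts as $\Fr$.

Let $u$ be a word of length at most $N+1$ containing a non-zero digit vector. Let $\Omega_u\subset R_k$ be the open set of $z$ such that $\Phi_0^i\Phi_uz\in\U$ for $0\leq i\leq N$. By Step~2, and since $\Phi_0$ preserves trivial states, $\Phi_0^N\Phi_uz$ is trivial for all $z\in\Omega_u$. A family of trivial bundles on $\Xb$ over a reduced base is pulled back from the base, and the frame at $x'$ then trivializes it. We obtain a morphism
\[\Psi_u=\Phi_0^N\Phi_u:\Omega_u\to R_k.\]
If $\Phi_uz$ is already trivial, then $z\in\Omega_u$ and $\Phi_uz=\Fr^{-N}\Psi_uz$.

\emph{Step 4: conclusion.} Let $(\E_n)$ be the path of $E$. It eventually lies in $\U$, so by Step~2 it eventually passes through trivial states at intervals of length at most $N+1$. Two consecutive trivial states are related by a power of $\Fr$ if the digits between them vanish, and by a map $\Fr^{-N}\Psi_u$ otherwise.

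Suppose that the second case occurs infinitely often. By Proposition~\ref{prop:gaps}, a product of maps $\Psi_u\Fr^m$ with $m\geq1$ has a fixed point. This is a periodic path with a non-zero digit, against Step~1.

Hence $a_n=0$ for large $n$. From some point on, $(\E_n)$ is a stratified bundle on the projective variety $\Xb$ all of whose terms are trivial. Such a stratified bundle is trivial, as the maps $F^*$ are bijective on global sections. So $\nu^*E$ is trivial, and $E$ has finite monodromy.
\end{proof}

\begin{example}\label{ex:siegel}
Let $X$ be a connected component of the moduli space of principally polarized abelian varieties of dimension $g\geq2$, with level $n\geq3$ prime to $p$. By the toroidal compactifications of \cite{FC} and tame specialization \cite[XIII]{SGA1}, $\pi^t(X)$ is a quotient of the profinite completion of a congruence subgroup $\Gamma\subset\mathrm{Sp}_{2g}(\Z)$. Every linear representation of $\Gamma$ in characteristic $p$ has finite image \cite{Mar}. Traces are therefore constant on the components of its representation varieties, so $\Gamma$ has finitely many irreducible representations in each dimension. Hence $\pi^{\rs}(X)=\pi^t(X)$.
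\end{example}

\subsection{The converse}

\begin{theorem}\label{thm:converse}
Let $k$ be uncountable. If $\pi^t(X)$ has infinitely many pairwise non-isomorphic irreducible representations $\rho_i$ of dimension $r$, then $X$ carries a regular singular stratified bundle of rank $r$ with infinite monodromy.
\end{theorem}
\begin{proof}
Each $\rho_i$ is defined over a finite field, so $E_{\rho_i}$ is isomorphic to one of its shifts. Its exponents are rational. By the uniqueness of $\tau$-extensions, its path, framed by a basis over that finite field, is eventually periodic. After a shift, $E_{\rho_i}$ thus comes from a periodic path in $\U$. Let $u_i$ be the word of digits in one period. We may assume that all these paths have the same type. Let $z_i\in Q$ represent the initial state, so that $\Phi_{u_i}z_i\simeq z_i$.

An uncountable algebraically closed field is $\aleph_1$-saturated. That is, countably many constructible conditions on countably many points have a common solution if any finitely many of them do. By Proposition~\ref{prop:descent} it suffices to construct a suitable infinite path. After passing to a subsequence, there are two cases.

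\emph{Case 1: the infinite words $u_i^\infty$ are pairwise distinct.} We may assume that the closure $Z$ of the $z_i$ is irreducible and that each non-empty open subset of $Z$ contains almost all $z_i$. Call a word $v$ \emph{good} if the domain of $\theta_v$ meets $Z$. This domain is open, so it then contains almost all $z_i$. For these $i$ all the words $vu_i^m$ are good.

A good word can therefore be extended to a longer good word which is not a prefix of a prescribed infinite word. Running through the countably many eventually periodic words, we get an infinite word which is not eventually periodic and has arbitrarily long good prefixes. By saturation, it is the digit sequence of an infinite path. This path has an irrational exponent, so the monodromy is infinite.

\emph{Case 2: all $u_i^\infty$ are equal to $u^\infty$, with $u$ of length $N$.} The numbers $\alpha(\lambda)$ with these digits lie in $(q^N-1)^{-1}\Z$, and they differ by at most $1$ as real numbers. For each open subgroup $\Pi\subset\pi^t(X)$, choose a smooth projective alteration $\overline Y_\Pi\to\Xb$ which generically dominates the cover attached to $\Pi$, and on which all $D_j$ become divisible by $q^N-1$. For a state $\E$, the sections $t^{-\alpha_i}e_i$ span a bundle $\E^\Pi$ on $\overline Y_\Pi$. It does not depend on the adapted basis, and
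\[(\Phi_u\E)^\Pi=F^{N*}\E^\Pi.\]

So for a path with digits $u^\infty$ and stratified bundle $E$, the sequence $(\E_{nN}^\Pi)_n$ extends the pullback of $E$ to a stratified bundle on $\overline Y_\Pi$. If this pullback is trivial, then $\E_0^\Pi$ is trivial. For a periodic path the converse holds as well. Thus, for each $\Pi$, the bundle $z_i^\Pi$ is trivial for only finitely many $i$.

There are countably many $\Pi$, and triviality of $\E^\Pi$ is a constructible condition. By saturation there is a path with digits $u^\infty$ such that no $\E_0^\Pi$ is trivial. Its stratified bundle is not trivialized by any tame cover, so it has infinite monodromy.
\end{proof}

\begin{remark}\label{rem:ss}
Let $X$ be a supersingular elliptic curve over $\overline{\FF}_p$. Its group of stratified line bundles is $\varprojlim_p\mathrm{Pic}^0(X)=\mathrm{Pic}^0(X)$, which is torsion. On the other hand $\pi^t(X)$ has infinitely many characters. So some hypothesis on $k$ is needed in Theorem~\ref{thm:converse}.
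\end{remark}

\section{The relative form of the conjecture}\label{sec:rel}

\subsection{Invariant subspaces}
Let $f:(Y,y)\to(X,x)$ be a morphism of pointed smooth connected varieties. By \cite{dJ} we can choose an alteration $g:Y'\to Y$, a smooth projective compactification $\overline Y$ of $Y'$ with strict normal crossings boundary, and a morphism $h:\overline Y\to\Xb$ whose restriction to $Y'$ lifts $fg$ to $X'$. Fix an ample divisor on $\overline Y$.

\begin{definition}
A \emph{marking} of a state $\E$ along $f$ is a saturated subsheaf $V\subset h^*\E$ which is a subbundle near $g^{-1}(y)$, and whose fibres at all points of $g^{-1}(y)$ correspond under the frame to one subspace $\ell\subset k^r$. We call $\ell$ the \emph{value} of $V$.
\end{definition}

Let $\Phi_aV$ be the marking of $\Phi_a\E$ which agrees with $F^*V$ on $Y'$. Its value is the Frobenius twist of $\ell$. By \eqref{eq:incl} there is $C\geq1$, depending only on $r$ and $h$, such that
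\begin{equation}\label{eq:deg}
|\deg\Phi_aV-q\deg V|\leq C.
\end{equation}
We call $V$ \emph{small} if $|\deg V|\leq C$. If $\Phi_aV$ is small, then so is $V$.

By Grothendieck's lemma \cite[Lemma~1.7.9]{HL}, torsion free quotients of bounded degree of sheaves in a bounded family form a bounded family. So the states in $\U$ with a small marking are parametrized by a constructible subset $Q_f$ of a relative Quot scheme of finite type over $Q$. The $\Phi_a$ are induced by inseparable partial maps of $Q_f$, defined where the result is again in $\U$ and small. To see this, repeat the proof of Lemma~\ref{lem:param} and form the saturation over $T^{(q)}$. Over a dense open subset of $T^{(q)}$ the quotient is flat with torsion free fibres, and we conclude by Noetherian induction.

\begin{lemma}\label{lem:stable}
Let $(\E_n)$ be an infinite path, with stratified bundle $E$ on $X$. A subspace $\ell\subset E_x=k^r$ is stable under $\pi(f^*E)$ if and only if it is the value of a marking $V_0$ of $\E_0$ which is a stratified subbundle on $Y'$. Such markings correspond to sequences of markings with $V_n=\Phi_{a_n}V_{n+1}$, and in such a sequence $V_n$ is small for large $n$.
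\end{lemma}
\begin{proof}
A stable subspace gives a stratified subbundle on $Y$, which we pull back and saturate. Conversely, suppose that $V_0$ is given. By Proposition~\ref{prop:known} ii), $\ell$ is stable under the identity component of $\pi(f^*E)$. Its orbit is therefore the fibre over $y$ of a connected finite \'etale cover $\tilde Y\to Y$, which carries a tautological subbundle. The subbundle $V_0|_{Y'}$ is its pullback along a lift $Y'\to\tilde Y$. This lift is proper and dominant, hence surjective, and it sends all of $g^{-1}(y)$ to $\ell$. So the orbit is a single point. The last sentence follows from Katz's theorem and \eqref{eq:deg}.
\end{proof}

When the exponents are well spread, stability can be detected on pieces of the path of bounded length.

\begin{lemma}\label{lem:window}
Let $(\E_n)$ be the path of $E$, and suppose that $f^*E$ has well spread exponents. There are $\delta\geq1$ and a set $\mathcal N\subset\mathbb N$ of positive upper density with the following property. Let $n\in\mathcal N$, and let $V_n$ be a marking of $\E_n$, with successive images $V_{n-1},\dots,V_0$. If $V_{n-\delta}$ is small, then the value of $V_0$ is stable under $\pi(f^*E)$.
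\end{lemma}
\begin{proof}
We first compute $\deg V_0$ modulo $q^n$. Let $\omega$ generate $\det V_n$ at the generic point. Then
\[\deg V_0=\sum_v\deg(v)\ord_v(F^{n*}\omega).\]
Here $v$ runs through the prime divisors of $\overline Y$, and the order is taken in the relevant exterior power of $h^*\E_0$. Near $v$, write $\omega=\sum_Ic_Ie_I$ in terms of exterior products of an adapted basis of $\E_n$. By \eqref{eq:basis},
\[\ord_v(F^{n*}\omega)=\min_I\Big(q^nv(c_I)-\sum_{i\in I}v(t^{\alpha_{i,<n}})\Big).\]
Modulo $q^n$, this vanishes unless $v$ lies over $D$. In that case it is congruent to minus a sum of some of the exponents \eqref{eq:pull} of $g^*f^*E$. Hence $\deg V_0\equiv\beta\bmod q^n$ for some $\beta$ in a finite set $B\subset\Lambda(f^*E)$, which is independent of $n$ and $V_n$.

Note that $\|\beta\|_{m+1}\geq\|\beta\|_m/p$. So the hypothesis gives $0<\epsilon\leq1/2$ and a set $\mathcal N$ of positive upper density with $\|\beta\|_{2n}\geq\epsilon$ for all $n\in\mathcal N$ and $\beta\in B\setminus\Z$. Choose $\delta$ with $2Cq^{-\delta}<\epsilon$. If $V_{n-\delta}$ is small, then \eqref{eq:deg} gives
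\[|\deg V_0|\leq2Cq^{n-\delta}<\epsilon q^n.\]
For $n\in\mathcal N$ this forces $\beta\in\Z$, and for large $n$ it forces $\deg V_0=\beta$.

The saturated subsheaves of $h^*\E_0$ with degree in $B\cap\Z$ are parametrized by a scheme of finite type. Those which are stable on $Y'$ under the differential operators of order $<q^n$ form a closed subset. These subsets decrease with $n$, so they are eventually constant. Now $V_0$ lies in the $n$-th one, since it equals $F^{n*}V_n$ on $Y'$. After removing finitely many elements from $\mathcal N$, it follows that $V_0|_{Y'}$ is a stratified subbundle, and Lemma~\ref{lem:stable} applies.
\end{proof}

\subsection{Proof of the relative theorem}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
For i), Chevalley's theorem says that $\pi(f_0^*E)$ is the stabilizer of a line in a representation of $\pi(E)$. Replace $E$ by the corresponding bundle. It then suffices to show that a line $\ell_0\subset E_x$ which is stable under $\pi(f_0^*E)$ is stable under $\pi(f^*E)$. Suppose that it is not. Choose the basis of $E_x$ so that $\ell_0$ is a coordinate line, and put $\mathfrak S=\{\ell_0\}$. For ii), let $\mathfrak S$ be the set of all non-zero proper subspaces of $k^r$. In both cases $\mathfrak S$ is invariant under Frobenius twists, and none of its members is stable under $\pi(f^*E)$.

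Let $(\E_n)$ be the path of $E$, and take $\delta$ and $\mathcal N$ from Lemma~\ref{lem:window}. Shrinking $\mathcal N$, we may assume that the word $u=a_{n-\delta}\cdots a_{n-1}$ is the same for all $n\in\mathcal N$. Let $W$ be the set of states in the domain of $\theta_u$ which have no marking $V$ along $f$, with value in $\mathfrak S$, such that $\Phi_uV$ is small. Its complement in that domain is the image of a constructible subset of $Q_f$, so $W$ is constructible. By Lemma~\ref{lem:window}, $\E_n\in W$ for all large $n\in\mathcal N$.

Split each $\theta_a$ into two partial maps, according to whether the argument lies in $W$ or not. The tail of the path of $E$ gives an infinite word in this larger alphabet, all of whose factors have non-empty domain. Some factor which applies $\Phi_u$ to a state in $W$ occurs with positive upper density. Proposition~\ref{prop:closing} gives a periodic path which, in each period, applies $\Phi_u$ to a state in $W$.

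Let $\rho$ be the representation of $\pi^t(X)$ attached to this path by Proposition~\ref{prop:descent}. Suppose that a member of $\mathfrak S$ were stable under $\rho(\pi^t(Y))=\pi(f^*E_\rho)$. By Lemma~\ref{lem:stable} there would be compatible markings with values in $\mathfrak S$, small for all large $n$. This contradicts the definition of $W$. Part ii) follows.

For i), Lemma~\ref{lem:stable} gives compatible markings of the $\E_n$ along $f_0$, with value $\ell_0$ and small for large $n$. We can thus run the same argument on the part of $Q_{f_0}$ where the value is $\ell_0$. The periodic path then carries compatible markings along $f_0$ with value $\ell_0$. So $\ell_0$ is stable under $\rho(\pi^t(Y_0))$ but not under $\rho(\pi^t(Y))$, against the hypothesis.
\end{proof}

\begin{corollary}\label{cor:rel}
Let $f:Y\to X$ be a morphism of smooth connected varieties and let $E$ be a regular singular stratified bundle on $X$.
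\begin{itemize}
\item[i)] If $\pi^t(Y)\to\pi^t(X)$ is trivial and $f^*E$ has well spread exponents, for instance if $Y$ is proper, then $f^*E$ is trivial.
\end{itemize}
Suppose now that $E$ has well spread exponents.
\begin{itemize}
\item[ii)] If $\pi^t(Y)\to\pi^t(X)$ is surjective, then $\pi(f^*E)=\pi(E)$.
\item[iii)] If the commutator subgroup of $\pi^t(X)$ is pro-$p$ and $E$ is irreducible, then $E$ has rank one.
\item[iv)] If $\pi^t(X)$ has an open prosolvable subgroup, then the identity component of $\pi(E)$ is solvable.
\end{itemize}
\end{corollary}
\begin{proof}
For i) and ii), use Theorem~\ref{thm:2} i) to compare $f$ with a point and with the identity of $X$. Under the hypothesis of iii), all irreducible representations of $\pi^t(X)$ over $k$ have dimension one, so Theorem~\ref{thm:2} ii) applies.

For iv), pass to a tame cover so that $\pi^t(X)$ is prosolvable and $\pi(E)$ is connected. It suffices to show that $E$ has rank $r=1$ if it is irreducible. By Mal\v{c}ev's theorem \cite[Thm.~3.6]{Weh}, a solvable subgroup of $\GL_r(k)$ has a triangularizable subgroup of index bounded in terms of $r$. As $\pi^t(X)$ is finitely generated, there is a connected tame cover on which all its $r$-dimensional representations are triangularizable. Since $\pi(E)$ is connected, $E$ stays irreducible on this cover. Theorem~\ref{thm:2} ii) gives $r=1$.
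\end{proof}

\begin{remark}
Two questions are left open. The first is whether Theorem~\ref{thm:2} holds for all exponents. Proposition~\ref{prop:gaps} deals with long runs of zero digits only when they act through the Frobenius of a parameter space, and this fails for general $X$. The second is whether an isomorphism on $\pi^t$ always induces one on $\pi^{\rs}$. This is known for proper homogeneous spaces \cite{Bat} and for surjective morphisms of smooth projective varieties \cite{SZ,La2}.
\end{remark}

\end{document}
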